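\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Riesz basis property in higher dimensions]
{Riesz basis property of multidimensional Schr\"odinger operators
with periodic, antiperiodic and Neumann boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimensions one and two, the root functions of $-\Delta+v$ with a
bounded complex potential are known to form a Riesz basis with
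parentheses. We show that in higher dimensions the answer depends on
the arithmetic of the unperturbed problem. On a cube of any
dimension, with periodic, antiperiodic, Dirichlet or Neumann boundary
conditions, the property holds for every bounded, almost everywhere
continuous potential, however large. On a three-dimensional cube it
holds for every bounded potential. On the other hand, there is a
smooth three-dimensional example in which the norms of all partial
sums of the spectral expansion, ordered by energy, tend to infinity.
On some irrational flat tori, and on cubes of dimension $d\geq6$ for
almost every quasimomentum, there are potentials for which no
arrangement of the root functions gives a basis with parentheses.
\end{abstract}

\maketitle

\section{Introduction}

Consider the Schr\"odinger operator
\be \label{L}
Lu=-\Delta u+v(x)u
\ee
with a bounded complex-valued potential, on a closed Riemannian
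manifold or on a cube with self-adjoint boundary conditions. Its
spectrum is discrete, and by Keldysh's theorem \cite{Ke} its root
functions are complete in $L^2$. We are concerned with the
convergence of expansions in these functions.

By a \emph{basis with parentheses} for $L$ we mean a sequence of
finite-dimensional $L$-invariant subspaces $\E_j$ such that every
$f\in L^2$ is, in a unique way, the sum of a convergent series
$\sum f_j$ with $f_j\in\E_j$. It is a \emph{Riesz basis with
parentheses} if, in addition, $\|f\|^2\asymp\sum\|f_j\|^2$. Each
$\E_j$ is spanned by root functions. No order of the eigenvalues is
prescribed in this definition.

For the Hill operator on $[0,\pi]$ the theory is well developed.
Large periodic and antiperiodic eigenvalues come in pairs
$\lambda_n^\pm$ close to $n^2$, and putting each pair in parentheses
always gives a Riesz basis (Shkalikov \cite{Sh79}; see also
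\cite{DM06}). Gesztesy and Tkachenko \cite{GT} and Djakov and
Mityagin \cite{DM12} found out when the parentheses can be removed.
This is so exactly when the distance from $\lambda_n^+$ to the nearby
Dirichlet eigenvalue is $O(|\lambda_n^+-\lambda_n^-|)$ along the
indices with $\lambda_n^+\neq\lambda_n^-$. Batal \cite{Ba} proved, for
$L^p$-potentials with $p>1$, that the Neumann eigenvalue serves
equally well. All these criteria start from the decomposition with
parentheses.

In higher dimensions it is the existence of such a decomposition that
is in question. The basic result goes back to Markus, Katsnelson
\cite{Kat} and Agranovich. Its final form is due to Markus and
Matsaev (see \cite[\S 6]{Ma} and the surveys \cite{Ag,Sh16}). For
bounded perturbations it reads as follows.

\emph{Let $L^0\geq0$ be a self-adjoint operator with compact
resolvent, and let $N(E)$ count its eigenvalues below $E$. If
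\be \label{MM}
\liminf_{E\to\infty}N(E)/E<\infty,
\ee
then every bounded perturbation of $L^0$ has a Riesz basis with
parentheses. The parentheses collect the eigenvalues lying between
consecutive circles $|\lambda|=E_j$, for a suitable sequence
$E_j\to\infty$.}

By Weyl's law, (\ref{MM}) holds for the Laplacian only if the
dimension $d$ is at most $2$. For $d\geq3$ the general theory gives
only summability by the Abel--Lidskii method. Convergence is known
when the gaps in the spectrum of $L^0$ are long compared with the
perturbation, as on round spheres; see \cite{MS} for recent work on
multiple eigenvalues. On a cube of dimension $d\geq3$, however, the
gaps are bounded, so this covers only small potentials. To our
knowledge, \emph{it was not known whether (\ref{L}) always has a
basis with parentheses when $d\geq3$, even on a cube.}

In this paper we show that the answer is positive for cubes and
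negative in general. Call a flat torus \emph{rational} if
$Sp(-\Delta)\subset\tau\Z$ for some $\tau>0$. On the cube
$[0,2\pi]^d$ we consider the Dirichlet ($Dir$) and Neumann ($Neu$)
conditions, and the conditions $Per^k$, $k\in\R^d$, under which $u$
continues according to the rule $u(x+2\pi n)=e^{2\pi ik\cdot n}u(x)$,
$n\in\Z^d$. The periodic and antiperiodic problems correspond to
$k=0$ and $k=(\frac12,\dots,\frac12)$.

\begin{Theorem} \label{T1}
Consider $L$ on a rational flat torus, or on the cube with the
boundary conditions $Dir$, $Neu$ or $Per^k$, $k\in\mathbb{Q}^d$.

{\rm (a)} In every dimension, if $v$ is continuous, then $L$ has a
Riesz basis with parentheses. For suitable $\theta$ and $\tau>0$, the
parentheses may be taken to collect the eigenvalues lying between
consecutive lines $\Re\lambda=\theta+\tau j$, $j\in\Z$. On the cube
it is enough that $v$ be bounded and continuous almost everywhere.

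{\rm (b)} If $d=3$, then $L$ has a Riesz basis with parentheses for
every $v\in L^\infty$.
\end{Theorem}

For a finite set $F\subset Sp(L)$, let $P_F$ be the corresponding
Riesz projection. The next theorem shows that the restriction $d\le2$
in the classical result is sharp for Schr\"odinger operators, even
with smooth and arbitrarily small potentials.

\begin{Theorem} \label{T2}
For every $d\geq3$ there are a smooth Riemannian metric on
$(\R/2\pi\Z)^d$ and a constant $c>0$ with the following property. For
every $\e\neq0$ the operator $L=-\Delta+\e e^{ix_2}$ has real
spectrum, and
\be \label{growth}
\|P_{Sp(L)\cap(-\infty,E)}\|\geq c\,|\e|\,E^{1/16}
\ee
for all sufficiently large $E\notin Sp(L)$. Hence no sequence of
these partial sums converges strongly to the identity.
\end{Theorem}

One might still hope to restore convergence by grouping the
eigenvalues in some other way. In general this is impossible, already
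in flat geometry.

\begin{Theorem} \label{T3}
{\rm (a)} Let $d\geq8$, and let $\Delta=\sum_j\alpha_j\partial_j^2$ on
$(\R/2\pi\Z)^d$, where all $\alpha_j>0$, $\alpha_1=\dots=\alpha_4=1$,
and $\alpha_5=\dots=\alpha_8=\alpha$ is irrational. Then there is an
entire potential for which $L$ has no basis with parentheses.

{\rm (b)} Let $d\geq6$. For almost every $k\in\R^d$ there is a
continuous periodic potential such that the problem $Per^k$ on the
cube has only simple eigenvalues and has no basis with parentheses.
\end{Theorem}

Thus, on the eight-dimensional torus of Theorem~\ref{T3}(a), every
continuous potential gives a basis with parentheses \emph{if and only
if $\alpha$ is rational}. We do not know whether the stronger failure
described in Theorem~\ref{T3} can occur for $3\le d\le5$, or whether
Theorem~\ref{T1}(b) holds for $d\geq4$.

We obtain Theorem~\ref{T1}(a) from the following statement. It takes
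the place of the one-dimensional localization
$\lambda_n^\pm=n^2+O(1)$.

\begin{Theorem} \label{T4}
Consider $L$ on a flat torus with $Sp(-\Delta)\subset\Z$. Suppose
that $v$ is continuous, or that the torus is $(\R/2\pi\Z)^d$ and $v$
is bounded and continuous almost everywhere. Then the operator
$U=e^{-2\pi iL}$ has countable spectrum. In particular, the closure
of $Sp(L)+\Z$ is countable.
\end{Theorem}

Let us show that Theorem~\ref{T4} implies Theorem~\ref{T1}(a). Extend
$v$ from the cube evenly in the cases $Dir$ and $Neu$, and
periodically in the case $Per^k$ with $qk\in\Z^d$, $q\in\mathbb N$.
The problem on the cube becomes the restriction, to a reducing
subspace, of a problem on $(\R/4\pi\Z)^d$ or on $(\R/2\pi q\Z)^d$. So,
in both parts of Theorem~\ref{T1}, it is enough to consider tori.
After a change of scale we have $Sp(-\Delta)\subset\Z$.

Choose $\theta\in(0,1)$ so that $e^{-2\pi i\lambda}\notin Sp(U)$
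whenever $\Re\lambda=\theta$. By Theorem~\ref{T4}, this excludes only
countably many $\theta$. For $\Re\lambda\in\theta+\Z$ we have
$$
(L-\lambda)^{-1}=i\,(1-e^{2\pi i\lambda}U)^{-1}
\int_0^{2\pi}e^{it\lambda}e^{-itL}\,dt .
$$
The right-hand side is uniformly bounded on the parts of these lines
where $|\Im\lambda|\le\|v\|_\infty+1$. On the remaining parts the
resolvent has norm at most $1$. Now Lemma~\ref{Riesz} below gives
Theorem~\ref{T1}(a).

Several of our tools come from other contexts. The use of the
propagator over one period of the free motion goes back to Weinstein
\cite{We}. The decomposition along rational subspaces is close in
spirit to \cite{AM}. We organize it by means of a graded
$C^*$-algebra of the type used in the $N$-body problem \cite{ABG}.
The counterexamples use one-sided potentials, as in Gasymov's paper
\cite{Ga}. As in the one-dimensional criteria, large projections
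arise from pairs of eigenvalues whose coupling is much larger than
their distance. What has to be shown is that such pairs can obstruct
all choices of parentheses at once.

\section{Preliminary Results}

In this section $L^0\geq0$ is a self-adjoint operator with compact
resolvent, $V$ is a bounded operator, and $L=L^0+V$. Later, $V$ will
be the operator of multiplication by $v$. We write
$R_\lambda=(\lambda-L)^{-1}$ and $R^0_\lambda=(\lambda-L^0)^{-1}$. The
first lemma is a standard argument of perturbation theory.

\begin{Lemma} \label{Riesz}
Let $x_0<-\|V\|-1$ and $x_{j}\geq x_{j-1}+1$ for $j\geq1$. Suppose
that $R_\lambda$ and $R^0_\lambda$ exist and are uniformly bounded on
the lines $\Re\lambda=x_j$. Let $P_j$ be the Riesz projection of $L$
for the strip $x_{j-1}<\Re\lambda<x_j$. Then the ranges of the $P_j$
form a Riesz basis with parentheses.
\end{Lemma}

\begin{proof}
Let $P_j^0$ be the corresponding projections of $L^0$. Let $C_j$ be
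the boundary of the rectangle $x_{j-1}<\Re\lambda<x_j$,
$|\Im\lambda|<\|V\|+1$. On all these contours and on all the lines,
the identity
$$
R_\lambda-R^0_\lambda=R^0_\lambda(V+VR_\lambda V)R^0_\lambda
$$
gives
\be \label{RR}
|\langle(R_\lambda-R^0_\lambda)f,g\rangle|\le
C\,\|R^0_\lambda f\|\,\|(R^0_\lambda)^*g\|.
\ee
The points $x_j$ are separated from each other and from $Sp(L^0)$.
Therefore $\sum_j\int_{C_j}|\lambda-\mu|^{-2}|d\lambda|\le C$,
uniformly in $\mu\in Sp(L^0)$. By the spectral theorem and the Cauchy
inequality, $\sum_j|\langle(P_j-P_j^0)f,g\rangle|\le C\|f\|\|g\|$.
Hence all finite sums $\sum\pm P_j$ are uniformly bounded.

Next, $\|R_\lambda-R^0_\lambda\|=O(\operatorname{dist}(\lambda,
[0,\infty))^{-2})$ far from the half-line $[0,\infty)$. So we may
open the contour and write
$$
\sum_{j\le N}(P_j-P_j^0)=\frac1{2\pi i}\int_{\Re\lambda=x_N}
(R_\lambda-R^0_\lambda)\,d\lambda .
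$$
If $f_\mu$ are the components of $f$ in the eigenspaces of $L^0$,
then
$$
\int_{\Re\lambda=x_N}\|R^0_\lambda f\|^2\,|d\lambda|
=\pi\sum_\mu\frac{\|f_\mu\|^2}{|x_N-\mu|}.
$$
This is at most $C\|f\|^2$ and tends to $0$ as $N\to\infty$. In view
of (\ref{RR}), $\sum_{j\le N}P_jf\to f$. Averaging over the signs in
$\sum\pm P_jf$ now gives $\|f\|^2\asymp\sum\|P_jf\|^2$.
\end{proof}

Let $(e_j)$ be an orthonormal basis with $L^0e_j=\mu_je_j$. Let $G$
be a totally ordered abelian group having a least positive element
$\mathbf1$, and assign to each $j$ a \emph{charge} $\chi(j)\in G$. We
say that $V$ \emph{raises the charge} if $\langle Ve_i,e_j\rangle=0$
unless $\chi(j)>\chi(i)$.

\begin{Lemma} \label{triang}
If $V$ raises the charge, then $L$ and $L^0$ have the same
eigenvalues, with the same algebraic multiplicities. If, moreover,
$\chi(j)=\chi(i)+\mathbf1$ and a finite set $F\subset Sp(L)$ contains
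exactly one of the numbers $\mu_i,\mu_j$, then
\be \label{link}
\|P_F\|\geq\frac{|\langle Ve_i,e_j\rangle|}{|\mu_i-\mu_j|}.
\ee
\end{Lemma}

\begin{proof}
For large $|\Im\lambda|$ we have
$R_\lambda=\sum_{p\geq0}R^0_\lambda(VR^0_\lambda)^p$. Each factor $V$
increases the charge by at least $\mathbf1$. Therefore
$$
\langle R_\lambda e_i,e_i\rangle=\frac1{\lambda-\mu_i},\qquad
\langle R_\lambda e_i,e_j\rangle=
\frac{\langle Ve_i,e_j\rangle}{(\lambda-\mu_i)(\lambda-\mu_j)}
\quad\text{if }\chi(j)=\chi(i)+\mathbf1 .
$$
By analytic continuation these formulas hold on the whole resolvent
set. The first one shows that the Riesz projection of $L$ at a point
$\mu$ has trace $\#\{i:\mu_i=\mu\}$. Integrating the second one
around $F$, we get (\ref{link}).
\end{proof}

\begin{Lemma} \label{chain}
Suppose that $L$ acts on each of its root subspaces as a single
Jordan block. Suppose also that for every $M$ there is an infinite
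sequence $\lambda_1,\lambda_2,\dots$ of distinct eigenvalues such that
$\|P_F\|\geq M$ whenever a finite set $F$ contains some $\lambda_i$
but not $\lambda_{i+1}$. Then $L$ has no basis with parentheses.
\end{Lemma}

\begin{proof}
Assume that $(\E_j)$ is such a basis, and let $Q_N$ be the projection
onto $\E_1+\dots+\E_N$ along the other subspaces. The $Q_N$ are
uniformly bounded, say $\|Q_N\|<M$. Their ranges and kernels are
invariant under the resolvent, so they commute with it.

The only projections commuting with a Jordan block are $0$ and $I$.
So the range of $Q_N$, being spanned by root vectors, is the range of
$P_{F_N}$ for a finite set $F_N$. Two commuting projections with the
same range coincide, whence $Q_N=P_{F_N}$. Since $Q_N\to I$ strongly,
$\lambda_1\in F_N$ for large $N$. As $F_N$ is finite, it contains
some $\lambda_i$ but not $\lambda_{i+1}$. Thus $\|Q_N\|\geq M$, a
contradiction.
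\end{proof}

\section{Proofs of Theorem \ref{T4} and Theorem \ref{T1}(b)}

In this section $L^0=-\Delta$ on a flat torus with dual lattice
$\Lambda$. The functions $e_\eta=e^{i\eta\cdot x}$, $\eta\in\Lambda$,
form an orthonormal basis with respect to the normalized measure, and
$v=\sum v_\xi e_\xi$. We assume that $|\eta|^2\in\Z$ on $\Lambda$.
Hence $2\eta\cdot\xi\in\Z$ for $\eta,\xi\in\Lambda$, and
$e^{-2\pi iL^0}=I$. We denote by $\Pi_n$ the orthogonal projection
onto $\ker(L^0-n)$.

We first construct an algebra that will contain $U$. Let
$S\subset\R^d$ be a subspace spanned by vectors of $\Lambda$, and let
$\pi_S$ be the orthogonal projection onto $S$. Put
$$
\Lambda_S=\Lambda\cap S,\qquad \Lambda^S=\pi_S\Lambda .
$$
We have $2p\cdot\xi\in\Z$ for $p\in\Lambda^S$ and $\xi\in\Lambda_S$.
So $\Lambda^S$ is a lattice in $S$, and $\Lambda_S$ has finite index
in it. For $p,q\in\Lambda^S$ with $p-q\in\Lambda_S$, define
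$$
E^S_{pq}\,e_\eta=
\begin{cases}e_{\eta+p-q}&\text{if }\pi_S\eta=q,\\
0&\text{otherwise.}\end{cases}
$$
These operators are matrix units:
$E^S_{pq}E^S_{q'r}=\delta_{qq'}E^S_{pr}$ and $(E^S_{pq})^*=E^S_{qp}$.
Let $\A_S$ be their closed linear span. Then $\A_{\{0\}}=\C I$. For
$S\neq\{0\}$, the $C^*$-algebra $\A_S$ is isomorphic to a finite
direct sum of copies of the algebra $\mathcal K$ of compact operators
on $\ell^2$, one copy for each coset in $\Lambda^S/\Lambda_S$. It
contains every operator of the form
\be \label{gen}
e_\eta\mapsto f(\pi_S\eta)\,e_{\eta+\xi},\qquad
\xi\in\Lambda_S,\quad f\in c_0(\Lambda^S).
\ee

The product $E^S_{pq}E^{S'}_{p'q'}$ shifts $\eta$ by a fixed vector
of $\Lambda_{S+S'}$ if $\pi_{S'}\eta=q'$ and $\pi_S(\eta+p'-q')=q$,
and it annihilates $e_\eta$ otherwise. These two conditions depend
only on $\pi_{S+S'}\eta$, and they hold for at most one value of this
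vector. Hence
\be \label{graded}
\A_S\,\A_{S'}\subset\A_{S+S'}.
\ee
Let $J_r$ be the closed linear span of all $\A_S$ with
$\dim S\geq r$. By (\ref{graded}), $\A=J_0$ is a unital $C^*$-algebra,
and $J_1\supset\dots\supset J_{d+1}=\{0\}$ are closed two-sided
ideals in it.

\begin{Proposition} \label{count}
Every operator $a\in\A$ has countable spectrum.
\end{Proposition}

\begin{proof}
Let $\sigma_r$ be the spectrum of the image of $a$ in $\A/J_r$. Since
$\A=\C I+J_1$, the set $\sigma_1$ has at most one point. We show that
if $\sigma_r$ is countable, where $1\le r\le d$, then so is
$\sigma_{r+1}$. This suffices, because $\sigma_{d+1}=Sp(a)$.

Put $B=\A/J_{r+1}$ and $J=J_r/J_{r+1}$; we may assume that $J\neq0$.
If $S\neq S'$ both have dimension $r$, then
$\A_S\A_{S'}\subset J_{r+1}$ by (\ref{graded}). So the images of these
algebras in $B$ annihilate each other, and $J$ is their $c_0$-direct
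sum. Since $\mathcal K$ is simple, each image is a direct sum of
copies of $\mathcal K$. Therefore $J$ has a faithful nondegenerate
representation $\rho$ by compact operators.

As $J$ is an ideal, $\rho$ extends to a unital representation of $B$.
The $*$-homomorphism $b\mapsto(\rho(b),b+J)$ is injective on $B$, so
it preserves spectra. Writing $b$ for the image of $a$ in $B$, we get
$$
\sigma_{r+1}=Sp(\rho(b))\cup\sigma_r .
$$
For $z\notin\sigma_r$ the operator $\rho(b)-z$ is invertible modulo
compact operators, and for large $|z|$ it is invertible. The set
$\C\setminus\sigma_r$ is connected, since $\sigma_r$ is compact and
countable. By the analytic Fredholm theorem, $Sp(\rho(b))$ is discrete
in this set. Hence $\sigma_{r+1}$ is countable.
\end{proof}

We write $U(v)=e^{-2\pi i(L^0+V)}$.

\begin{Lemma} \label{trig}
If $v$ is a trigonometric polynomial, then $U(v)\in\A$.
\end{Lemma}

\begin{proof}
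Let $V(t)=e^{itL^0}Ve^{-itL^0}$. Since $e^{-2\pi iL^0}=I$, the Dyson
series takes the form
$$
U(v)=I+\sum_{n\geq1}(-i)^n\int_{0<t_1<\dots<t_n<2\pi}
V(t_n)\cdots V(t_1)\,dt ,
$$
and it converges in norm. Its $n$-th term is a finite linear
combination of the operators
$$
e_\eta\mapsto\bigg(\int_{0<t_1<\dots<t_n<2\pi}
\exp\Big(i\sum_jt_j(2\eta\cdot\xi_j+c_j)\Big)dt\bigg)\,
e_{\eta+\xi_1+\dots+\xi_n},
$$
where $\xi_j\in\Lambda$ and
$c_j=|\xi_1+\dots+\xi_j|^2-|\xi_1+\dots+\xi_{j-1}|^2$. Let $S$ be the
span of $\xi_1,\dots,\xi_n$. The integral depends only on
$\pi_S\eta$. By the Riemann--Lebesgue lemma it tends to $0$ as
$\pi_S\eta\to\infty$. So the operator has the form (\ref{gen}).
\end{proof}

For a bounded function $w$ put $\kappa(w)=\sup_n\|w\,\Pi_n\|$.

\begin{Lemma} \label{approx}
If $\|v\|_\infty,\|v'\|_\infty\le A$, then
$\|U(v)-U(v')\|\le C(A)\,\kappa(v-v')$.
\end{Lemma}

\begin{proof}
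Let $w=v-v'$ and $L'=L^0+V'$. Parseval's identity in $t$ gives
$$
\int_0^{2\pi}\|w\,e^{-itL^0}f\|^2dt=2\pi\sum_n\|w\,\Pi_nf\|^2
\le2\pi\kappa(w)^2\|f\|^2 .
$$
Combining this with
$e^{-itL'}=e^{-itL^0}-i\int_0^te^{-i(t-s)L^0}V'e^{-isL'}ds$, we obtain
$\int_0^{2\pi}\|w\,e^{-itL'}f\|\,dt\le C(A)\kappa(w)\|f\|$. It remains
to use the formula
$$
U(v)-U(v')=-i\int_0^{2\pi}e^{-i(2\pi-t)L}\,w\,e^{-itL'}dt. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $v^{(j)}$ be the Fej\'er means of $v$, so that
$\|v^{(j)}\|_\infty\le\|v\|_\infty$. We claim that
$\kappa(v-v^{(j)})\to0$. Then $U(v)\in\A$ by Lemmas \ref{trig} and
\ref{approx}, and Proposition~\ref{count} completes the proof.

For continuous $v$ the claim is clear. In the other case we use a
theorem of Bourgain (see \cite{Ja}, and also \cite{AM}): \emph{if
$\phi_j$ are normalized eigenfunctions of the Laplacian on
$(\R/2\pi\Z)^d$, then every weak limit of the measures
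$|\phi_j|^2dx$ is absolutely continuous.} If the claim fails, then
along a subsequence there are such eigenfunctions with
$\|(v-v^{(j)})\phi_j\|\geq\e>0$ and $|\phi_j|^2dx\to\mu$ weakly.

Let $\delta>0$. The points at which the oscillation of $v$ is at
least $\delta$ form a compact null set. So this set has an open
neighborhood $O$ with $\mu(\overline O)<\delta$. Outside $O$ we have
$|v-v^{(j)}|\le2\delta$ for all large $j$. Hence
$\e^2\le4\delta^2+4\|v\|_\infty^2\delta$, which is false for small
$\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(b)]
We may assume that $v_0=0$. Fix $A\geq\max(1,\|v\|_\infty)$ and an
integer $T\geq10A^2+A$, and put $\Pi^{(n)}=\sum_{|j-n|\le T}\Pi_j$.
The Hilbert--Schmidt norm of $\Pi^{(n)}V\Pi^{(n)}$ is given by
$$
\|\Pi^{(n)}V\Pi^{(n)}\|_{HS}^2=\sum_{\xi\neq0}|v_\xi|^2r_\xi(n),
$$
where $r_\xi(n)$ is the number of $\eta\in\Lambda$ for which both
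$|\eta|^2$ and $|\eta+\xi|^2$ lie in $[n-T,n+T]$. All such $\eta$ lie
on the $4T+1$ planes $2\eta\cdot\xi+|\xi|^2=i$, where $i\in\Z$ and
$|i|\le2T$.

This has two consequences. First, a plane contains $O(X)$ lattice
points of norm $O(\sqrt X)$, so $\sum_{n\le X}r_\xi(n)\le C_TX$
uniformly in $\xi$. Second, on each of these planes $|\eta|^2$ equals
a constant plus a value of a positive definite rational binary
quadratic form. By the Landau--Bernays theorem \cite{Be}, the integers
represented by a positive definite integral binary form have density
zero. So, for fixed $\xi$, we have $r_\xi(n)=0$ for all $n$ outside a
set of density zero.

Choose a finite set of vectors $\xi$ outside which
$C_T\sum|v_\xi|^2<1/200$. Apply the second fact to this finite set,
and the first fact with Chebyshev's inequality to the remaining
$\xi$. We find infinitely many $n$ with
$\|\Pi^{(n)}V\Pi^{(n)}\|\le1/10$.

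For such an $n$, let $\Re\lambda=n+\frac12$ and $f=(\lambda-L)u$. Put
$u_1=\Pi^{(n)}u$ and $u_2=u-u_1$. Projecting the equation, we get
$$
\tfrac12\|u_1\|\le\|f\|+\tfrac1{10}\|u_1\|+A\|u_2\|,\qquad
T\|u_2\|\le\|f\|+A\|u_1\|+A\|u_2\| .
$$
The second inequality gives $A\|u_2\|\le\frac1{10}(\|f\|+\|u_1\|)$.
The first one then gives $\|u\|\le C\|f\|$ with an absolute constant.
So Lemma~\ref{Riesz} applies.
\end{proof}

\section{Proof of Theorem \ref{T2}}

It is enough to consider $d=3$. For $d>3$ we take the product with a
flat torus and restrict $L$ to functions of the first three
variables.

Denote the coordinates by $(r,y,t)$, with $r\in[-\pi,\pi]$. Choose
smooth real $2\pi$-periodic functions $b$ and $c$ such that
$$
b(r)=r\ \ (|r|\le2),\qquad c(r)=1+r^{10}\ \ (|r|\le1),\qquad
c(r)\geq2\ \ (1\le|r|\le\pi).
$$
Consider the metric
$$
dr^2+dy^2+c(r)^{-1}\big(dt+b(r)\,dy\big)^2 .
$$
Its volume density is $c^{-1/2}$. After conjugation by $c^{1/4}$,
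which does not change the potential $\e e^{iy}$, the operator
$L^0=-\Delta$ becomes
$$
-\partial_r^2+q(r)-(\partial_y-b\,\partial_t)^2-c\,\partial_t^2
\qquad\text{in }L^2(dr\,dy\,dt),
$$
with a smooth real periodic function $q$. On the functions
$\phi(r)e^{i(my+kt)}$ it acts as
$$
h_{m,k}=-\partial_r^2+W,\qquad W=q+(m-kb)^2+k^2c .
$$
We allow $m$ to be real. Let $E_0(m)\le E_1(m)\le\dots$ be the
eigenvalues of $h_{m,k}$ on the circle, and let $\phi_n(m)$ be real
normalized eigenfunctions. The dependence on $k$ is suppressed.

\begin{Lemma} \label{osc}
Let $k$ be large, $0\le m\le k^{7/8}$ and $0\le n\le2\sqrt k$. Then
$E_n(m)$ is simple, and $\phi_n(m)$ can be chosen smooth in $m$.
Uniformly in $m$ and $n$,
\be \label{o1}
E_n(m)=k(k+2n+1)+k^2(m/k)^{10}+O(k^{7/10}),
\ee
\be \label{o2}
|\partial_mE_n(m)|\le Ck^{-1/8},\qquad
\|\partial_m\phi_n(m)\|\le Ck^{-1/5}.
\ee
\end{Lemma}

\begin{proof}
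Put $r_0=m/k\le k^{-1/8}$ and $\delta=k^{-1/5}$. We compare $h_{m,k}$
with the harmonic oscillator
$$
h^0=-\partial_r^2+W^0,\qquad W^0=(m-kr)^2+k^2(1+r_0^{10}),
$$
on the line. Its eigenvalues are $k(k+2n+1)+k^2r_0^{10}$.

Let $\phi$ be a real normalized eigenfunction of $h_{m,k}$ with
eigenvalue $E\le k^2+6k^{3/2}$. For $|r-r_0|\geq\delta$ we have
$W-E\geq\frac12k^{8/5}$. Use Agmon's identity
$$
\int\big|(e^\psi\phi)'\big|^2+\int(W-E-\psi'^2)e^{2\psi}\phi^2=0
$$
with $\psi=\frac12k^{4/5}\min\{\delta,(|r-r_0|-\delta)_+\}$. It shows
that
\be \label{agmon}
\int_{|r-r_0|\geq2\delta}(\phi'^2+\phi^2)=O(k^{-N})
\quad\text{for every }N.
\ee
The same holds for the eigenfunctions of $h^0$ in this energy range.

On the interval $|r-r_0|\le3\delta$ we have $|r|\le Ck^{-1/8}$, and
therefore
$$
|W-W^0|\le C+Ck^2k^{-9/8}\delta=O(k^{7/10}).
$$
Cut off the eigenfunctions of $h^0$ to this interval and use them as
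test functions in the min-max principle. This gives the upper bound
in (\ref{o1}) for $n\le2\sqrt k+1$. In particular
$E_n\le k^2+6k^{3/2}$, so (\ref{agmon}) applies to $\phi_n$. Cutting
off these eigenfunctions in turn gives the lower bound in (\ref{o1})
for the same $n$. Consequently, for $n\le2\sqrt k$, the eigenvalue
$E_n$ is at distance at least $k$ from all other eigenvalues of
$h_{m,k}$. So $E_n$ and $\phi_n$ depend smoothly on $m$.

We have $\partial_mE_n=2\int(m-kb)\phi_n^2$. The identity
$\int W'\phi_n^2=0$ reads
$$
2\int b'\,(m-kb)\,\phi_n^2=\int(k^{-1}q'+kc')\,\phi_n^2 .
$$
For $|r-r_0|\le2\delta$ we have $b'=1$ and $|c'|\le Ck^{-9/8}$. In
view of (\ref{agmon}), this proves the first estimate in (\ref{o2}).
Finally, first-order perturbation theory and (\ref{agmon}) give
$\|\partial_m\phi_n\|\le2k^{-1}\|(m-kb)\phi_n\|\le C\delta$.
\end{proof}

The functions $\phi_n(m)e^{i(my+kt)}$, with $m,k\in\Z$ and $n\geq0$,
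form an eigenbasis of $L^0$. Assign to them the charge $m$. The
potential $\e e^{iy}$ raises the charge. By Lemma~\ref{triang},
$Sp(L)=Sp(L^0)\subset\R$.

Let $E\notin Sp(L)$ be large, and put $E'=E-\frac12E^{3/8}$. Let
$\ell$ be the least positive integer with $\ell(\ell+1)\geq E'$, and
let $n\geq0$ be the largest integer with
$n(n+1)\le\ell(\ell+1)-E'$. Put $k=\ell-n$. Then $n\le\sqrt{2\ell}$,
$k\sim E^{1/2}$, and
$$
k(k+2n+1)=\ell(\ell+1)-n(n+1)=E'+O(E^{1/4}).
$$
Since $k^{3/4}\sim E^{3/8}$, formula (\ref{o1}) gives
$$
E_n(0)=E-\big(\tfrac12+o(1)\big)E^{3/8},\qquad
E_n(\lfloor k^{7/8}\rfloor)=E+\big(\tfrac12+o(1)\big)E^{3/8}.
$$
Hence $E_n(m)<E<E_n(m+1)$ for some integer $m$ with
$0\le m<\lfloor k^{7/8}\rfloor$. By (\ref{o2}),
$$
E_n(m+1)-E_n(m)\le Ck^{-1/8},\qquad
\langle\phi_n(m),\phi_n(m+1)\rangle\geq\tfrac12 .
$$
Now (\ref{link}) gives (\ref{growth}). The last assertion of
Theorem~\ref{T2} follows from the Banach--Steinhaus theorem. \qed

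\section{Proof of Theorem \ref{T3}}

In both parts we verify the assumptions of Lemma~\ref{chain} by means
of (\ref{link}).

\subsection*{Part (a)}
Here $L^0e_\eta=Q(\eta)e_\eta$, where $Q(\eta)=\sum\alpha_j\eta_j^2$
and $\eta\in\Z^d$. Let $\xi$ be the vector with $\xi_1=\xi_5=1$ and
all other coordinates zero. Complete $\xi$ to a basis of $\Z^d$, with
$\xi$ as the first vector. Write $\zeta\succ0$ if the last nonzero
coordinate of $\zeta$ in this basis is positive. This is a total
order, and $\xi$ is its least positive element.

Let $Y$ be the Banach space of entire potentials
$$
v=\sum_{\zeta\succ0}v_\zeta e^{i\zeta\cdot x},\qquad
\|v\|_Y=\sum|v_\zeta|e^{|\zeta|^2}<\infty .
$$
Every $v\in Y$ raises the charge $\chi(\eta)=\eta$. So, by
Lemma~\ref{triang}, the eigenvalues and their multiplicities do not
depend on $v\in Y$.

\begin{Lemma} \label{jordan}
For all $v$ in a dense $G_\delta$ subset of $Y$ we have
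$v_\xi\neq0$, and $L$ acts on each root subspace as a single Jordan
block.
\end{Lemma}

\begin{proof}
Fix an eigenvalue $\mu$. Let $\eta^1\prec\dots\prec\eta^r$ be the
solutions of $Q(\eta)=\mu$, and let $\Pi$ be the orthogonal projection
onto $\ker(L^0-\mu)$. The nilpotent part of $L$ at $\mu$ is
$$
N(v)=\frac1{2\pi i}\oint(\lambda-\mu)R_\lambda\,d\lambda ,
$$
where the integral is taken over a fixed small circle. It is
holomorphic in $v\in Y$. If $r\geq2$, we have a single Jordan block
exactly when $N(v)^{r-1}\neq0$. As $s\to0$, we have
$N(sv)=s\,\Pi V\Pi+O(s^2)$. Moreover,
$$
\langle(\Pi V\Pi)^{r-1}e_{\eta^1},e_{\eta^r}\rangle
=\prod_{j=1}^{r-1}v_{\eta^{j+1}-\eta^j},
$$
which is nonzero for a suitable $v$. So the holomorphic map
$N^{r-1}$ does not vanish identically on $Y$, and its zero set is
closed and nowhere dense. There are countably many $\mu$, so Baire's
theorem completes the proof.
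\end{proof}

\begin{Lemma} \label{path}
For every $\e>0$ there is an infinite sequence of eigenvalues
$\lambda_1<\lambda_2<\dots$ such that, for each $i$, we have
$\lambda_{i+1}-\lambda_i<\e$ and
$$
\lambda_i=Q(\eta),\qquad\lambda_{i+1}=Q(\eta+\xi)
\qquad\text{for some }\eta\in\Z^d.
$$
\end{Lemma}

\begin{proof}
We may assume that $\e<1$. Since $\alpha$ is irrational, Kronecker's
theorem gives, for each $j\in\{1,3\}$ and each choice of the sign of
$b$, integers $a,b$ with
$$
a\equiv b\equiv j\pmod4,\qquad 0<a+\alpha b<\e .
$$
Necessarily $a$ and $b$ have opposite signs. Fix these four pairs
$(a,b)$, and let $K$ exceed all the numbers $a^2$ and $b^2$.

Call a pair of integers $(k,l)$ admissible if $k,l\geq K$,
$k+\alpha l\geq2K(1+\alpha)$, and $k,l$ are both $\equiv2$ or both
$\equiv3\pmod4$. In the first case take $j=1$, and in the second take
$j=3$. Of the two pairs $(a,b)$ with this $j$, take the one for which
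the passage to $(k+a,l+b)$ decreases the larger of $k,l$ (either pair
will do if $k=l$). Since $\max(k,l)\geq2K$, the pair $(k+a,l+b)$ is
again admissible.

Put $\eta_1=(a-1)/2$ and $\eta_5=(b-1)/2$. These integers are even if
$j=1$ and odd if $j=3$. In both cases $k-\eta_1^2$ and $l-\eta_5^2$
are positive and $\equiv2\pmod4$. By Legendre's theorem, each of them
is a sum of three squares. So we can choose the other coordinates of
$\eta$, with $\eta_i=0$ for $i>8$, in such a way that
$$
Q(\eta)=k+\alpha l,\qquad Q(\eta+\xi)=(k+a)+\alpha(l+b).
$$
Starting from any admissible pair and repeating this step, we get the
required sequence.
\end{proof}

Let $v$ be as in Lemma~\ref{jordan}. If a finite set $F$ contains a
term $\lambda_i$ of the sequence in Lemma~\ref{path}, but not
$\lambda_{i+1}$, then $\|P_F\|\geq|v_\xi|/\e$ by (\ref{link}). Since
$\e$ is arbitrary, Lemma~\ref{chain} proves part (a).

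\subsection*{Part (b)}
Put $\nu=d-1\geq5$, and write $x=(x_1,x')$, $k=(k_1,k')$ and
$\eta=(\eta_1,\eta')$. The eigenfunctions of $L^0$ are
$e^{i(\eta+k)\cdot x}$, with eigenvalues $|\eta+k|^2$. These are
simple for all $k$ outside a countable union of hyperplanes. Let
$\rho_1\le\rho_2\le\dots$ be the numbers $|\eta'+k'|$,
$\eta'\in\Z^\nu$.

\begin{Lemma} \label{gaps}
For almost every $k'$,
\ $\sum_j\rho_{j+1}^{5/2}(\rho_{j+1}-\rho_j)^2<\infty$.
\end{Lemma}

\begin{proof}
We use Kendall's variance method \cite{Ken}, regarding $k'$ as a
uniformly distributed point of $\R^\nu/\Z^\nu$. Let $R\geq\nu$ and
$0<h\le1$, and let $\Omega$ be the shell $R<|p|\le R+h$ in $\R^\nu$.
The number of $\rho_j$ in $(R,R+h]$ is a periodic function of $k'$.
Its mean is $|\Omega|\geq cR^{\nu-1}h$, and its other Fourier
coefficients are $\int_\Omega e^{-2\pi i\gamma\cdot p}dp$,
$\gamma\in\Z^\nu\setminus\{0\}$. By the usual bounds for the Fourier
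transforms of spheres and balls, their moduli do not exceed
$$
CR^{(\nu-1)/2}|\gamma|^{-(\nu-1)/2}\min(h,|\gamma|^{-1}).
$$
By Parseval's identity the variance is at most $CR^{\nu-1}h$. So, by
Chebyshev's inequality, $(R,R+h]$ contains no $\rho_j$ with
probability at most $CR^{1-\nu}/h$.

Let $D(R)$ be the distance from $R$ to the least $\rho_j>R$. A unit
step in $\eta'$ changes $|\eta'+k'|$ by at most $1$, so $D(R)\le1$.
Therefore the mean of $D(R)$ is at most
$$
\int_0^1\min(1,CR^{1-\nu}/h)\,dh\le CR^{1-\nu}\log R .
$$
Since $\nu\geq5$, it follows that $\int_\nu^\infty R^{5/2}D(R)\,dR$
is finite almost surely. It remains to note that
$\int_{\rho_j}^{\rho_{j+1}}D(R)\,dR=\frac12(\rho_{j+1}-\rho_j)^2$.
\end{proof}

Fix $k$ for which the eigenvalues are simple and the conclusion of
Lemma~\ref{gaps} holds. Consider the two families of eigenvalues
$$
\{\rho_j^2+k_1^2\}\qquad\text{and}\qquad\{\rho_j^2+(1+k_1)^2\},
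$$
which correspond to $\eta_1=0$ and $\eta_1=1$. Start from a large
member $\lambda_1$ of the first family. Given $\lambda_i$, let
$\lambda_{i+1}$ be the least member of the other family that exceeds
$\lambda_i$. The step $s_i=\lambda_{i+1}-\lambda_i$ is at most the
length of the gap of that family which ends at $\lambda_{i+1}$.
Different steps correspond to different gaps. So Lemma~\ref{gaps}
gives
\be \label{steps}
\sum_i\lambda_i^{1/4}s_i^2<\infty .
\ee

One of $\lambda_i,\lambda_{i+1}$ belongs to a vector $(0,\eta')$, and
the other to a vector $(1,\eta'+\zeta_i)$, where
$|\zeta_i|\le C\lambda_i^{1/2}$. Put
$$
a_\zeta=\sup\{\lambda_i^{1/16}s_i:\ \zeta_i=\zeta\},
\qquad\zeta\in\Z^\nu,
$$
with $a_\zeta=0$ if there is no such $i$. By (\ref{steps}),
$\sum(1+|\zeta|)^{1/4}a_\zeta^2<\infty$. By the Salem--Zygmund
inequality \cite[Chapter 6]{Ka}, for each $p\geq1$ there is a choice
of signs such that
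$$
\bigg\|\sum_{2^{p-1}\le|\zeta|<2^p}\pm a_\zeta e^{i\zeta\cdot x'}
\bigg\|_\infty\le C\bigg(p\sum_{2^{p-1}\le|\zeta|<2^p}a_\zeta^2
\bigg)^{1/2}\le C\sqrt p\;2^{-p/8}.
$$
Hence there is a continuous periodic function $w(x')$ whose Fourier
coefficients satisfy $|w_\zeta|=a_\zeta$.

Take $v(x)=e^{ix_1}w(x')$. This potential raises the charge
$\chi(\eta)=\eta_1$. By Lemma~\ref{triang}, all eigenvalues of $L$ are
simple, and
$$
\|P_F\|\geq|w_{\zeta_i}|/s_i\geq\lambda_i^{1/16}
$$
whenever a finite set $F$ contains $\lambda_i$ but not
$\lambda_{i+1}$. Since $\lambda_i\to\infty$, the tails of the sequence
$(\lambda_i)$ satisfy the assumption of Lemma~\ref{chain}. This proves
part (b) and completes the proof of Theorem~\ref{T3}. \qed

\end{document}
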